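\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\cone}{\mathbf{C}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

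\title{Compact Special Lagrangians with Prescribed Conical Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every special Lagrangian cone in $\C^n$ with smooth link, $n\geq 3$, occurs as an isolated singularity of a compact special Lagrangian in a compact Calabi-Yau manifold, namely a flat torus which is independent of the cone. No stability, symmetry or integrability of the cone is assumed. In dimension three, any finite list of such cones is the complete list of singularities of a compact embedded special Lagrangian, both in a flat torus and in a simply connected Ricci-flat threefold.

These results follow from a stabilisation theorem: in the tori we consider, a compact graded Lagrangian can be made special by taking connected sums with sufficiently many tori and handles. The mechanism is a cohomogeneity-one surgery which lowers the Lagrangian angle by an amount independent of the geometry of the Lagrangian.
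\end{abstract}

\tableofcontents

\section{Introduction}

Singular special Lagrangians in compact Calabi-Yau manifolds are needed both in the Strominger-Yau-Zaslow picture of mirror symmetry \cite{SYZ} and in Joyce's programme for Lagrangian mean curvature flow \cite{Joyce15}. The best understood singularities are the isolated conical ones, whose regularity, deformation theory and desingularisation were worked out by Joyce \cite{JoyceII,JoyceV}. Local models are plentiful. Already in $\C^3$ there are the torus cone of Harvey-Lawson \cite{HL}, the torus cones of Haskins \cite{Haskins} and Carberry-McIntosh \cite{CM}, and the higher genus cones of Haskins-Kapouleas \cite{HK}. The general theory, however, takes the compact singular object as given. This leaves a basic question: \emph{which special Lagrangian cones occur as singularities of compact special Lagrangians in compact Calabi-Yau manifolds?}

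There are two difficulties. The cone has to be closed up without losing the special Lagrangian condition, in an ambient metric that cannot be adjusted locally. Moreover, unless the cone is stable in the sense of \cite{JoyceII}, perturbation arguments meet an obstruction space. Earlier constructions relax the requirements on the ambient space. Imagi \cite{Imagi} realises the stable Harvey-Lawson cone in a compact \emph{almost} Calabi-Yau threefold, and Chan \cite{Chan} studies cones placed at singular points of the ambient threefold. Pacini \cite{Pacini} and Dimler-Gaia \cite{DG} construct examples with several conical singularities in $\C^n$. For smooth special Lagrangians, Bryant \cite{Bryant} realises every closed oriented $3$-manifold in a germ of a Calabi-Yau threefold, and Butscher \cite{Butscher}, Y.-I. Lee \cite{YLee}, D. Lee \cite{DLee} and Joyce \cite{JoyceV} form connected sums of submanifolds which are already special.

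In this work we show that every cone with smooth link occurs. Our starting point is the observation underlying the work of Madnick and Wood \cite{MW}. A cohomogeneity-one Lagrangian in the zero level set of the moment map is described by a planar profile curve $\gamma$, and its Lagrangian angle
\begin{equation}\label{eq-angle}
\theta=\arg\gamma'+(n-1)\arg\gamma
\end{equation}
does not depend on the group. The formula remains valid when the orbit is replaced by the link of any special Lagrangian cone, as in \cite{Haskins,JoyceSym,CU}. We use it twice. A figure-eight profile curve closes up an arbitrary cone to a compact graded Lagrangian, whose angle is far from constant. A profile curve of constant angle gives a neck, and by inserting a dense array of such necks, each leading to a flat torus, we lower $\sup|\theta|$ by a definite amount. After finitely many rounds the angle is as small as we please.

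The Lagrangian has by then become very complicated, and a small angle is of no use unless the threshold for perturbing it to zero is independent of this complexity. We obtain such a threshold from one further array of necks. Their sizes act as free point charges which absorb errors locally, and they also remove the obstructions at the singular points.

The strategy of reducing an error by many connected sums, and then using further sums to remove a cokernel, is due to Taubes \cite{Taubes} in the setting of anti-self-dual metrics. Related ideas appear in the Runge theorems of Donaldson \cite{Donaldson} and Gournay \cite{Gournay}. The treatment of small necks as poles of a linear equation is familiar from \cite{JoyceV} and from Kapouleas' doubling constructions \cite{Kapouleas}.

\subsection*{Overview of Results}

Let $n\geq3$, let $\mathcal O\subset\C$ be the ring of integers of an imaginary quadratic field, for example $\Z[i]$, and let
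\[X:=\C^n/\mathcal O^n\]
with its standard flat Calabi-Yau structure. We call a cone \emph{regular} if its link is a closed embedded submanifold of the unit sphere.

\begin{theorem}[Realisation of Special Lagrangian Cones]\label{thm-A}
Let $\cone\subset\C^n$ be a regular special Lagrangian cone. Then $X$ contains a compact special Lagrangian whose singular set consists of one point modelled on $\cone$, one point modelled on $e^{i\pi/n}\cone$, and finitely many transverse double points.
\end{theorem}

The second cone cannot be omitted in general (Example \ref{ex-wu}). In dimension three there is no restriction at all, and the result transfers to a manifold with holonomy $\SU(3)$. Let $\varsigma=e^{2\pi i/3}$, and let $\widehat X$ be the crepant resolution of $(\C/\Z[\varsigma])^3/\langle\varsigma\rangle$, a simply connected projective Calabi-Yau threefold. Write $E$ for its exceptional divisor and $[\omega]$ for the pullback of the flat K\"ahler class. For small $t>0$, let $\omega_t$ be the Ricci-flat metric in the class $[\omega]-t[E]$.

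\begin{theorem}[Prescribed Singularities in Dimension Three]\label{thm-B}
Let $\cone_1,\dots,\cone_k\subset\C^3$ be regular special Lagrangian cones, $k\geq0$. Let $W$ be a compact connected orientable $3$-manifold whose boundary is the disjoint union of their links.
\begin{itemize}
\item[(a)] For any distinct $x_1,\dots,x_k\in X$, there is a compact embedded special Lagrangian in $X$ which is modelled on $\cone_j$ at $x_j$ and is smooth elsewhere.
\item[(b)] For all sufficiently small $t>0$, there is a compact embedded special Lagrangian in $(\widehat X,\omega_t)$ which is modelled on $\cone_1,\dots,\cone_k$ at $k$ points and is smooth elsewhere.
\end{itemize}
In both cases the complement of the $k$ points is diffeomorphic to the interior of $W\,\#\,aT^3\,\#\,b(S^1\times S^2)$ for some $a,b\geq 0$.
\end{theorem}

Both results are deduced in Section \ref{sec-7} from the following one. A \emph{straight conifold} is a compact graded immersed Lagrangian with finitely many singular points, near which it coincides with regular special Lagrangian cones and has angle $0$ (Definition \ref{def-conifold}). There need not be any singular points.

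\begin{theorem}[Stabilisation]\label{thm-C}
Let $L$ be a straight conifold in $X$. Then there is a special Lagrangian conifold in $X$ with the same vertices and cones, which is diffeomorphic to a stabilisation of $L$. It is embedded apart from finitely many transverse double points, and is embedded if $n=3$.
\end{theorem}

With the Gromov-Lees $h$-principle, this gives a topological condition which is necessary and sufficient for a list of cones to occur in $X$ (Theorem \ref{thm-formal}). We do not estimate the number of summands, and for $n\geq4$ we do not remove the double points.

\medskip
\noindent\textbf{Conventions:}
\begin{enumerate}
\item Special Lagrangians have angle $0$. Lagrangians are immersed, and may be disconnected, unless we say otherwise.
\item A \emph{stabilisation} of an oriented $n$-manifold is a connected sum of its components with finitely many copies of $T^n$ and $S^1\times S^{n-1}$.
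\item We put $G:=r^{2-n}/(2-n)$ on $\R^n$, so that $dG=r^{1-n}dr$ and $\Delta G=|S^{n-1}|\delta_0$.
\item For $\lambda>0$, we write $\lambda L\subset\lambda X$ for the result of multiplying all lengths by $\lambda$.
\end{enumerate}

\section{Preliminaries}

\subsection{Lagrangian Conifolds}

Let $(Y,J,\omega,\Omega)$ be a flat Calabi-Yau manifold. An oriented Lagrangian immersion $F\colon L\to Y$ is \emph{graded} if it is equipped with a function $\theta\colon L\to\R$ such that $F^*\Omega=e^{i\theta}\vol$. Its mean curvature is then $\vec H=J\nabla\theta$. We write $A$ for the second fundamental form, and $h(u,v,w)=\langle A(u,v),Jw\rangle$ for the associated symmetric $3$-tensor.

Fix regular special Lagrangian cones $\cone_1,\dots,\cone_k$. Fix also $\mu\in(2,3)$ such that none of them carries a nonzero homogeneous harmonic function with degree in $(2,\mu]$.

\begin{definition}\label{def-conifold}
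A \emph{conifold} with distinct \emph{vertices} $x_1,\dots,x_k\in Y$ is a graded Lagrangian immersion $F\colon L\to Y$ with the following property. Outside a compact set, $L$ is the disjoint union of punctured neighbourhoods of $0$ in the $\cone_j$. On these ends $\theta\to0$ and
\[F(x)=x_j+x+O(r^{\mu-1})\qquad\text{as }r=|x|\to0,\]
with the corresponding bounds on all derivatives. The conifold is \emph{straight} if $F(x)=x_j+x$ for small $r$. It is \emph{embedded} if $F$ is injective and omits the vertices.
\end{definition}

The closure of an embedded special Lagrangian conifold is a compact special Lagrangian with isolated conical singularities in the sense of \cite{JoyceV}. Every conifold defines an integral cycle, and Stokes' theorem holds on it for bounded forms with integrable differential.

\subsection{Lagrangian Graphs}

A positive function $\rho$ on $L$ is a \emph{scale with constant $K$} if $|\nabla^jA|\leq K\rho^{-1-j}$ for $j\leq10$, each intrinsic ball $B(x,\rho(x)/K)$ is relatively compact, and $\rho$ varies by at most a factor $K$ on each such ball. Near $x$, we may then parametrise $L$ as a graph over a ball in $T_xL$ of radius comparable to $\rho(x)$. For a tensor $T$, let $|T|_k(x)$ be its $C^{k,1/2}$ norm in this chart, with derivatives and H\"older quotients weighted by the powers of $\rho(x)$ that make them scale like $|T|$. We write $T=O(\phi)$ if $|T|_k\leq C\phi$, where $k\leq 4$ is the order of differentiability in use.

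The following lemma, and the $C^{2,1/2}$ Schauder estimates, use the bounds on $\nabla^jA$ only for $j\leq2$.

\begin{lemma}[Lagrangian Graphs]\label{lem-graph}
There are $c,C>0$, depending only on $n$ and $K$, with the following properties. Each closed $1$-form $\beta$ with $|\beta|_1\leq c\rho$ determines a Lagrangian immersion $F_\beta$. Define $\cF$ and $Q$ by
\[F_\beta^*\im\Omega=\cF(\beta)\,\vol,\qquad \cF(\beta)=\sin\theta+\dv\beta+Q(\beta).\]
Then $Q(0)=0$, and
\begin{equation}\label{eq-Q}
|Q(\beta)-Q(\beta')|_0\leq C\Big(|\theta|_0+\frac{|\beta|_1+|\beta'|_1}{\rho}\Big)\frac{|\beta-\beta'|_1}{\rho}.
\end{equation}
If $F_\beta$ is special, then $D\cF_\beta(\dot\beta)\,\vol=(\dv_\beta\dot\beta)\,\vol_\beta$, where the subscript refers to the metric induced by $F_\beta$.
\end{lemma}

\begin{proof}
For a tangent vector field $v$, direct calculation gives
\begin{align}
(F+Jv)^*\omega&=-d\big(v^\flat-\tfrac12h(v,v,\cdot)\big),\notag\\
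(F+Jv)^*\Omega&=e^{i\theta}\det\big(I-h(v,\cdot,\cdot)+i\nabla v\big)\,\vol.\label{eq-det}
\end{align}
Let $v$ be the small solution of the pointwise equation $v^\flat-\frac12h(v,v,\cdot)=\beta$, and put $F_\beta:=F+Jv$. Expanding the determinant gives (\ref{eq-Q}).

The variation field $J\dot v$ satisfies $\langle J\dot v,J\,dF_\beta(w)\rangle=\langle\dot v,w\rangle-h(v,\dot v,w)=\dot\beta(w)$. Its normal part therefore corresponds to the $1$-form $\dot\beta$. When $F_\beta$ is special the tangential part has no effect on $\cF$, so the last claim follows by linearising (\ref{eq-det}) along $F_\beta$.
\end{proof}

Given positive weights $w_0,w_1$, we put
\[\|f\|_0:=\sup\frac{|f|_0}{w_0},\qquad \|\beta\|_1:=\sup\frac{|\beta|_1}{w_1}\]
for functions and $1$-forms respectively. Near the vertices of a conifold we always take
\begin{equation}\label{eq-endweights}
\rho=r,\qquad w_0=\rho^{\mu-2},\qquad w_1=\rho^{\mu-1}.
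\end{equation}
On a fixed conifold, all such choices give equivalent norms. Locally $\beta=du$, and $\cF(du)=0$ is an elliptic equation for $u$. Hence small solutions are smooth, with weighted bounds on all derivatives, and define special Lagrangian conifolds with the same vertices and cones.

\begin{definition}
A special Lagrangian conifold is \emph{unobstructed} if
\[\dv\colon\{\beta: d\beta=0,\ \|\beta\|_1<\infty\}\longrightarrow\Big\{f:\textstyle\int f=0,\ \|f\|_0<\infty\Big\}\]
has a bounded right inverse. Elements of the kernel are called \emph{harmonic forms}.
\end{definition}

An unobstructed conifold is necessarily connected. Since $\int\cF(\beta)=0$ for all $\beta$, the implicit function theorem shows that every finite-dimensional space of harmonic forms is tangent to a smooth family of unobstructed special Lagrangian conifolds with the same vertices and cones.

\subsection{Lawlor Necks}

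Let $\Gr\cong\SU(n)/\SO(n)$ be the set of Lagrangian planes on which $\im\Omega$ vanishes, each oriented so as to be special. If $P,P'\in\Gr$ are transverse, then $P$ has an orthonormal basis $e_j$ such that $P'$ is spanned by the $e^{i\phi_j}e_j$, with $\phi_j\in(0,\pi)$ and $\sum\phi_j\in\pi\Z$. We call $(P,P')$ a \emph{Lawlor pair} if $\sum\phi_j=\pi$. This is an open condition, and it is satisfied by $(P,e^{i\pi/n}P)$. Exchanging the planes replaces $\phi_j$ by $\pi-\phi_j$. Thus for $n=3$, every transverse pair is a Lawlor pair in one of its two orders.

We recall Lawlor's examples \cite{Lawlor}, in the form given in \cite{JoyceV}. For $a_1,\dots,a_n>0$, set
\[\psi_j(y):=\int_{-\infty}^y\frac{a_j|x|\,dx}{(1+a_jx^2)\sqrt{\prod_l(1+a_lx^2)-1}},\qquad
N:=\Big\{\sum_je^{i\psi_j(y)}\sqrt{a_j^{-1}+y^2}\;x_je_j: y\in\R,\ x\in S^{n-1}\Big\}.\]
Then $N\cong\R\times S^{n-1}$ is an embedded special Lagrangian. Under the normalisation $n\sqrt{a_1\cdots a_n}=1$, the map $(a_j)\mapsto(\psi_j(\infty))$ is a homeomorphism onto the set of positive angles $(\phi_j)$ with sum $\pi$.

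As $y\to-\infty$ we have $\psi_j(y)=|y|^{-n}(1+O(y^{-2}))$, and $\phi_j-\psi_j(y)=\psi_j(-y)$. The two ends of $N$ are therefore the graphs, over $P$ and $P'$ respectively, of closed forms
\begin{equation}\label{eq-neck}
\pm dG+O(r^{-1-n}).
\end{equation}
The form $\kappa:=\frac1n\langle x,J\,\cdot\,\rangle$ on $N$ is closed because $N$ is Lagrangian, and is divergence-free because $N$ is also minimal. It too has the expansion (\ref{eq-neck}). All of these estimates are uniform on compact sets of Lawlor pairs.

\subsection{Flat Tori}

A real $n$-plane in $\C^n$ is \emph{rational} if it is spanned by vectors of $\mathcal O^n$. Its translates project to embedded flat tori in $X$. Two such tori with transverse planes always intersect.

\begin{lemma}[Chains of Rational Planes]\label{lem-chain}
(a) Rational planes are dense in the Lagrangian Grassmannian, and in $\Gr$.

(b) There are an integer $\ell$ and a compact set $\mathcal K_0$ of Lawlor pairs, depending only on $n$, with the following property. For each $P_0\in\Gr$ there are rational planes $P_1,\dots,P_\ell\in\Gr$, with $P_\ell=\R^n$, such that all $(P_{j-1},P_j)$ lie in $\mathcal K_0$. There is another such sequence for which all $(P_j,P_{j-1})$ lie in $\mathcal K_0$.
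\end{lemma}

\begin{proof}
(a) By the Cayley transform, unitary matrices with entries in the fraction field of $\mathcal O$ are dense in $\U(n)$. Dividing the first column by the determinant gives the same statement for $\SU(n)$. Now apply these matrices to $\R^n$.

(b) Let $\mathcal K_0$ be a compact neighbourhood of $\{(P,e^{i\pi/n}P)\}$ in the set of Lawlor pairs, and let $\ell$ be a large multiple of $n$. Divide a minimising geodesic in $\Gr$ from $P_0$ to $\R^n$ into equal parts by points $P'_0,\dots,P'_\ell$. For $0<j<\ell$, take $P_j$ rational and close to $e^{ij\pi/n}P'_j$. For the second sequence use $e^{-ij\pi/n}P_j'$.
\end{proof}

\section{Profile Curves and the Lagrangian Angle}\label{sec-3}

This section contains the two constructions based on (\ref{eq-angle}). In \S\ref{sec-3.1} we place an arbitrary cone in a straight conifold, and in \S\ref{sec-3.2} we make the angle of a straight conifold uniformly small.

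\subsection{Closing Up a Cone}\label{sec-3.1}

Let $\Sigma$ be the link of a regular special Lagrangian cone $\cone$, and let $\gamma$ be an immersed curve in $\C\setminus\{0\}$. At $x\in\Sigma$, an oriented orthonormal frame $(x,e_2,\dots,e_n)$ of $\cone$ is a special unitary basis of $\C^n$. The map $(t,x)\mapsto\gamma(t)x$ has the tangent frame $(\gamma'x,\gamma e_2,\dots,\gamma e_n)$. It is therefore a Lagrangian immersion with angle
\begin{equation}\label{eq-profile}
\theta=\arg(\gamma'\gamma^{n-1})=\arg\,(\gamma^n)'.
\end{equation}
For homogeneous $\Sigma$ this is the formula of \cite[\S4.4]{MW}. For $\Sigma=S^{n-1}\subset\R^n$, the curve $\{\im\gamma^n=n,\ 0<\arg\gamma<\pi/n\}$ gives the $\SO(n)$-invariant Lawlor neck, which we denote by $N_0$.

\begin{proposition}[Closing Up a Cone]\label{prop-close}
There is a straight conifold in $X$ with two vertices, whose cones are $\cone$ and $e^{i\pi/n}\cone$.
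\end{proposition}

\begin{proof}
Let $w\colon\R/\Z\to\{\im z\geq0\}$ be an immersed figure-eight which rests on the real axis, with $w(t)=t$ near $t=0$ and $w(t)\neq0$ for $t\neq0$. Put $\gamma=w^{1/n}$ on $(0,1)$, taking the argument in $[0,\pi/n]$. The resulting Lagrangian has ends on $\cone$ and $e^{i\pi/n}\cone$. Since $w$ has turning number zero, (\ref{eq-profile}) gives a grading which vanishes on both ends.

Both vertices are at the origin. To separate them, take a Hamiltonian which is supported in a small ball and is linear and nonzero near the origin. Apply its flow, for a short time, to the second end only. Then project to $X$.
\end{proof}

\subsection{Reducing the Angle}\label{sec-3.2}

\begin{proposition}[Angle Reduction]\label{prop-reduce}
Let $L$ be a straight conifold in $X$ and let $\delta>0$. Then there is a straight conifold with the same vertices and cones, obtained from $L$ by connected sums with tori, whose angle satisfies $|\theta|\leq\delta$.
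\end{proposition}

\begin{proof}
Suppose that $|\theta|\leq m$. We will find $c_1,C_1,\varepsilon_0>0$, depending only on $n$, and a conifold of the stated kind with
\begin{equation}\label{eq-step}
|\theta'|\leq m-\tfrac12c_1\varepsilon,\qquad \varepsilon:=\min\{\varepsilon_0,\,m/(6C_1)\}.
\end{equation}
Finitely many repetitions then prove the proposition.

Fix a smooth function $\chi$ with $\chi=1$ on $[0,1]$, $\chi'<0$ on $(1,6)$ and $\chi=0$ on $[6,\infty)$. We work on $\lambda L$ for large $\lambda$. Let $Z_\pm$ be maximal $1$-separated subsets of the compact sets $\{\pm\theta\geq m/2\}$. Writing $r_p$ for the intrinsic distance to $p$, define
\[\beta:=\sum_\pm\sum_{p\in Z_\pm}\pm\chi(r_p)\,r_p^{1-n}dr_p,\qquad g:=\sum_\pm\sum_{p\in Z_\pm}\pm\chi'(r_p)\,r_p^{1-n}.\]
The form $\beta$ is closed, and vanishes near the vertices. On a flat region its divergence away from the poles is $g$.

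For large $\lambda$, the number of nonzero terms at any point is bounded in terms of $n$, so $|g|\leq C_1$. If $\theta(x)\geq2m/3$, then $\theta>m/2$ on $B(x,10)$. This ball misses $Z_-$, and contains a point of $Z_+$ at distance between $2$ and $4$ from $x$. Hence $g(x)\leq-c_1$, where we may take $c_1\leq C_1$. Likewise $g\geq c_1$ where $\theta\leq-2m/3$. Since $C_1\varepsilon\leq m/6$, it follows that
\begin{equation}\label{eq-linearstep}
|\theta+\varepsilon g|\leq m-c_1\varepsilon\quad\text{everywhere}.
\end{equation}
It therefore suffices to construct a Lagrangian on which each value of the angle is within $c_1\varepsilon/2$ of a value of $\theta+\varepsilon g$.

\emph{The flat model.} Suppose first that the region under consideration lies in $\R^n\subset\C^n$, and fix a small $s>0$. Below, $o(\varepsilon)$ refers to $\varepsilon\to0$ with $s$ fixed, and is uniform in the positions of the poles. Outside the balls $B(p,s)$, the graph of $\varepsilon\beta$ has angle $\varepsilon g+o(\varepsilon)$.

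Take $p\in Z_+$ as origin. On $B(p,\frac12)$ we have $\beta=dG+dV$, where $\|V\|_{C^3}\leq C(n)$ and $\Delta V=g$. Put $a=\nabla V(0)$ and $B=\nabla^2V(0)$, and consider the neck
\[N_p:=i\varepsilon a+e^{i\varepsilon B}\big(\varepsilon^{1/n}N_0\big).\]
It has constant angle $\varepsilon\operatorname{tr}B=\varepsilon g(p)$. By (\ref{eq-neck}), its first end is, over $\{s\leq r\leq2s\}$, the graph of
\[\varepsilon\,d\big(G+\langle a,x\rangle+\tfrac12\langle Bx,x\rangle\big)+o(\varepsilon).\]
Use a cutoff function on this annulus to interpolate between a primitive of this form and $\varepsilon(G+V-V(0))$. This joins $N_p$ to the graph of $\varepsilon\beta$. By Taylor's theorem, the angle on the annulus differs from $\varepsilon g(p)$ by at most $C(n)s\varepsilon+o(\varepsilon)$. At points of $Z_-$, use the complex conjugate of $N_0$ in the same way. Now choose $s$, and then $\varepsilon_0$, so that all these errors are at most $c_1\varepsilon/6$ for $\varepsilon\leq\varepsilon_0$. Both choices depend only on $n$.

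\emph{The general case.} Fix $\varepsilon$ as in (\ref{eq-step}) and let $\lambda\to\infty$. The balls $B(p,20)$, for $p\in Z_\pm$, converge smoothly to flat balls, uniformly in $p$. We take the graph $F_{\varepsilon\beta}$ away from the poles, and insert the necks in unitary coordinates adapted to $T_pL$. For large $\lambda$, the additional error in the angle is at most $c_1\varepsilon/6$.

\emph{Closing the new ends.} The second end of $N_p$ is asymptotic to an affine Lagrangian plane, and is the graph of a form of size $O(r^{1-n})$. At a large radius, interpolate from its primitive to a small quadratic form whose graph is parallel to a rational plane. By Lemma \ref{lem-chain}(a), this can be done while changing the angle by at most $c_1\varepsilon/6$. The end now lies in a flat torus. Take a finite cover of this torus in which the ball enclosing the modified region embeds, and attach the complement of that ball. After rescaling by $\lambda^{-1}$, we obtain (\ref{eq-step}) from (\ref{eq-linearstep}).
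\end{proof}

\section{Gluing Along Networks}\label{sec-4}

In this section we prove a gluing theorem for Lawlor necks. For a bounded number of necks on smooth special Lagrangians, such theorems are contained in \cite{Butscher,YLee,DLee,JoyceV}. We need a version which preserves conical singularities, and whose constants are independent of the number of necks and of the volume.

\subsection{Networks}

\begin{definition}
A \emph{network} is a conifold $S$ together with finitely many \emph{edges} $e=(e^+,e^-)$. The \emph{marked points} $e^\pm\in S$ are all distinct, and $e^+,e^-$ have the same image, called the \emph{centre} of $e$. Writing $P_p:=e^{-i\theta(p)/n}T_pS\in\Gr$, we require $(P_{e^+},P_{e^-})$ to be a Lawlor pair.
\end{definition}

Suppose that the balls $B(p,d)$ about the marked points are disjoint. A \emph{form with poles} is a closed $1$-form $\beta$ on the complement of the marked points which has \emph{charges} $c_p\in\R$ such that, for some $M$,
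\[|c_p|\leq M,\qquad |\beta-c_pr_p^{1-n}dr_p|_1\leq Mr_p^{2-n}\ \text{ on }B(p,d),\qquad|\beta|_1\leq Mw_1\ \text{ elsewhere}.\]
On $B(p,d)$ the H\"older norm is taken at scale $r_p$. The least such $M$ is denoted $\|\beta\|$. The differential of a local Green's function has this behaviour at its pole. Divergences are always taken away from the poles. On a network, we call $\beta$ \emph{balanced} if $c_{e^+}=-c_{e^-}$ for every edge, and we write $c_e:=c_{e^+}$.

We consider the following conditions, involving constants $K$ and $d\leq1$ and a compact set $\mathcal K$ of Lawlor pairs.
\begin{itemize}
\item[(N1)] $\rho$ is a scale with constant $K$. The weights $w_0,w_1$ vary by at most a factor $K$ on each ball $B(x,\rho(x)/K)$, and satisfy $w_0\leq K$, $w_1\leq K\rho$ and $w_1^2\leq K\rho^2w_0$.
\item[(N2)] The balls $B(p,d)$ are disjoint graphs over the $P_p$ of slope at most $\frac1{10}$, and $\rho=w_0=w_1=1$ on them. All pairs $(P_{e^+},P_{e^-})$ lie in $\mathcal K$.
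\item[(N3)] For each $f$ with $\int_Sf=0$ and $\|f\|_0<\infty$, there is a balanced form $\beta$, depending linearly on $f$, with $\dv\beta=f$ and $\|\beta\|\leq K\|f\|_0$.
\item[(N4)] There is a balanced form $\beta_0$ with $\dv\beta_0=0$, $\|\beta_0\|\leq K$, and $c_e\geq1$ for all $e$.
\end{itemize}

\begin{theorem}[Uniform Gluing]\label{thm-glue}
There is $\tau_0=\tau_0(n,K,d,\mathcal K)>0$ with the following property. Let $S$ be a network in a flat torus which satisfies (N1)--(N4), let $0<\tau\leq\tau_0$, and suppose that
\[\int_S\im\Omega=0,\qquad|\theta|_2\leq\tau^{n+1}w_0.\]
(a) There is an unobstructed special Lagrangian conifold $L_\tau$ with the same vertices and cones as $S$. It is obtained topologically by joining $e^+$ to $e^-$ by a neck, for each edge $e$.

\noindent(b) Suppose that $S$ is special, and let $\tau\to0$ with $S$ fixed. Then:
\begin{itemize}
\item Away from the marked points, $L_\tau\to S$ locally smoothly, and in the weighted norm on the ends.
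\item In a fixed small ball about each centre, the piece replacing the two sheets is embedded. After dilation by $\tau^{-1}$, it converges locally smoothly to a Lawlor neck.
\item Every divergence-free balanced form on $S$ is a limit of harmonic forms on $L_\tau$, locally uniformly away from the marked points.
\end{itemize}
\end{theorem}

\begin{remark}\label{rem-local}
For a fixed special network, the construction takes place in an arbitrarily small neighbourhood of its closure. It is therefore valid, for small $\tau$, in any flat Calabi-Yau manifold, complete or not.
\end{remark}

In the rest of this section, constants depend only on $n,K,d,\mathcal K$. We set
\[\eta:=\tau^{1/(n+3)},\qquad s:=\tau/\eta=\eta^{n+2},\qquad b:=\tfrac1{2n+6},\quad\text{so that }\tau^b=\eta^{1/2}.\]

\subsection{The Approximate Solution}

By interior elliptic estimates, the bounds on $\beta_0$ hold also for its higher derivatives. At distance more than $s/2$ from the marked points, we take the Lagrangian $F_{\tau^n\beta_0}$.

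Fix an edge $e$, place its centre at the origin, and let $c\in[1,K]$ be the charge of $\beta_0$ along $e$. Near $e^\pm$, the conifold $S$ is a graph over $P_{e^\pm}$ of size $O(r^2+\tau^{n+1}r)$. Hence, over the annulus $\{s\leq r\leq2s\}$ in $P_{e^\pm}$, the Lagrangian $F_{\tau^n\beta_0}$ is the graph of
\begin{equation}\label{eq-match}
\pm c\tau^ndG+O(s^2+\tau^ns^{2-n})=\pm c\tau^ndG+O(s^2).
\end{equation}
Let $N$ be the Lawlor neck of $(P_{e^+},P_{e^-})$. By (\ref{eq-neck}), the ends of $c^{1/n}\tau N$ also have the form (\ref{eq-match}), because $\tau^{n+2}s^{-1-n}=s^2$. The annuli are simply connected, so we may join the two Lagrangians by interpolating between primitives. Doing this at every edge gives a conifold $S_\tau$, which is homologous to $S$. We identify $S_\tau$ with $S$ outside the annuli and the necks they enclose.

Let $U_e\subset S_\tau$ be the region which replaces $B(e^+,d)\cup B(e^-,d)$. On $U_e$ we redefine
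\[\rho:=|x|,\qquad w_0:=\rho^{b-n},\qquad w_1:=\rho^{1+b-n}.\]
Then $\rho\geq\tau/C$ on $U_e$, and $|\nabla^jA|\leq C\rho^{-1-j}$ on $S_\tau$ for $j\leq2$.

The angle $\theta_\tau$ of $S_\tau$ vanishes on the inner part of each neck. On the annuli it is $O(s+\eta^{2n})=O(\eta^{n+2})$, by (\ref{eq-match}) and the harmonicity of $G$. On the rest of $S_\tau$ we use (\ref{eq-det}) and $\dv\beta_0=0$. These give $O(\tau^{n+1}+(\tau/\rho)^{2n})$ on the outer part of $U_e$, and $O(\tau^{n+1}w_0+\tau^{2n}w_1^2\rho^{-2})$ outside the $U_e$. Altogether,
\begin{equation}\label{eq-error}
\theta_\tau=O(\eta^2\tau^n\rho^{-n})\ \text{ on }U_e,\qquad\theta_\tau=O(\tau^{n+1}w_0)\ \text{ elsewhere},
\end{equation}
in the norm $|\cdot|_1$. In particular, on $S_\tau$ we have
\begin{equation}\label{eq-weights}
\|\theta_\tau\|_0\leq C\eta^2\tau^{n-b},\qquad w_1/\rho\leq C\tau^{b-n},\qquad w_1^2/\rho^2\leq C\tau^{b-n}w_0.
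\end{equation}

\subsection{The Linearised Equation}

\begin{lemma}[Transplanting Balanced Forms]\label{lem-transplant}
Let $\beta$ be a balanced form whose divergence $f$ vanishes on the balls $B(p,d/10)$. There is a closed form $\widehat\beta$ on $S_\tau$, linear in $\beta$ and equal to $\beta$ outside the annuli and necks, such that
\[\|\widehat\beta\|_1\leq C\tau^{-b}\|\beta\|,\qquad\|\dv\widehat\beta-f\|_0\leq C\eta^{3/2}\|\beta\|.\]
\end{lemma}

\begin{proof}
Assume that $\|\beta\|=1$. On the neck at $e$, take the multiple of the rescaled form $\kappa$ which is asymptotic to $\pm c_e\,dG$. This is possible on both ends at once because $\beta$ is balanced. On the annuli, this form is $\pm c_edG+O(\tau^2s^{-1-n})$, whereas $\beta=\pm c_edG+O(s^{2-n})$. Both errors are $O(\eta^2s^{1-n})$. Interpolate between primitives to obtain $\widehat\beta$. Then $\widehat\beta=O(\rho^{1-n})$ on $U_e$, which gives the first estimate.

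The divergence of $\widehat\beta$ vanishes on the inner part of the neck. On the annuli the metric is Euclidean up to $O(\eta^n)$, so the divergence is $O(\eta^2s^{-n})$. On the rest of $U_e$ the metrics of $S$ and $S_\tau$ differ by $O((\tau/\rho)^n)$, so the two divergences differ by $O(\eta^n\rho^{-n})$. Outside the $U_e$ they differ by $O(\tau^nw_1^2\rho^{-2})=O(\tau^nw_0)$. Since $\eta^2\rho^{-n}\leq C\eta^{3/2}w_0$ on $U_e$, the second estimate follows.
\end{proof}

\begin{proposition}[Right Inverse]\label{prop-inverse}
For small $\tau$, the divergence on $S_\tau$ has a right inverse $\cR$, from functions of integral zero to closed forms, with $\|\cR f\|_1\leq C\tau^{-b}\|f\|_0$.
\end{proposition}

\begin{proof}
Let $\int f=0$ and $\|f\|_0=1$. Put $\nu=2+b-n<0$. By (\ref{eq-error}), $|\langle x,\vec H\rangle|\leq C\eta^2$ on $U_e$. Since $|\nabla\rho|\leq1$, we have
\[\Delta\rho^\nu=\nu\rho^{\nu-2}\big(n+(\nu-2)|\nabla\rho|^2+\langle x,\vec H\rangle\big)\leq\tfrac12\nu b\,w_0.\]
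By the maximum principle, the solution of $\Delta u_e=f$ on $U_e\cap\{\rho\leq d/2\}$ with zero boundary values satisfies $|u_e|\leq C\rho^\nu$. Multiply $u_e$ by a cutoff function which equals $1$ for $\rho\leq d/8$ and $0$ for $\rho\geq d/4$, and let $u$ be the sum over all edges. Schauder estimates give $\|du\|_1\leq C$.

The remainder $f_1=f-\Delta u$ has integral zero, satisfies $\|f_1\|_0\leq C$, and vanishes on each $U_e\cap\{\rho\leq d/8\}$. Define $f_2$ on $S$ by $f_2\vol_S=f_1\vol_{S_\tau}$, extended by zero. Then $\int_Sf_2=0$ and $\|f_2-f_1\|_0\leq C\tau^n$. Let $\beta$ be the balanced form given by (N3) for $f_2$, and put $\cR_0f:=du+\widehat\beta$. By Lemma \ref{lem-transplant},
\[\|\cR_0f\|_1\leq C\tau^{-b},\qquad\|\dv\cR_0f-f\|_0\leq C\eta^{3/2}.\]
The operator $\dv\circ\,\cR_0$ preserves the functions of integral zero, and is invertible on them by a Neumann series. Set $\cR:=\cR_0(\dv\circ\,\cR_0)^{-1}$.
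\end{proof}

\subsection{The Nonlinear Equation}

\begin{proof}[Proof of Theorem \ref{thm-glue}]
(a) Apply Lemma \ref{lem-graph} to $S_\tau$. We solve $\cF(\cR f)=0$, that is,
\begin{equation}\label{eq-fixed}
f=-\sin\theta_\tau-Q(\cR f).
\end{equation}
The right-hand side has integral zero, because $\int\cF(\beta)=\int_S\im\Omega=0$ for every $\beta$. By (\ref{eq-weights}), $\|\sin\theta_\tau\|_0\leq C_0\eta^2\tau^{n-b}$ for some $C_0$. Consider the functions of integral zero with $\|f\|_0\leq2C_0\eta^2\tau^{n-b}$. For these, $\beta=\cR f$ satisfies
\begin{equation}\label{eq-small}
\|\beta\|_1\leq C\eta^2\tau^{n-2b},\qquad|\beta|_1\leq C\eta^{3/2}\rho,
\end{equation}
so $F_\beta$ is defined. For two such forms, (\ref{eq-Q}) and (\ref{eq-weights}) give
\begin{equation}\label{eq-lip}
\|Q(\beta)-Q(\beta')\|_0\leq C\tau^{b-n}\eta^2\tau^{n-2b}\|\beta-\beta'\|_1=C\eta^{3/2}\|\beta-\beta'\|_1.
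\end{equation}
Thus $Q\circ\cR$ has Lipschitz constant at most $C\eta$, and (\ref{eq-fixed}) has a solution $f_*$ when $\tau$ is small. Put $\beta_*=\cR f_*$ and let $L_\tau$ be given by $F_{\beta_*}$. Its angle is small and has vanishing sine, so $L_\tau$ is special. Finally, $D\cF_{\beta_*}\circ\cR=I+O(\eta)$, so $D\cF_{\beta_*}$ has a right inverse $\cR_*$ of norm at most $C\tau^{-b}$. By the last part of Lemma \ref{lem-graph}, $L_\tau$ is unobstructed.

(b) The first two statements hold for $S_\tau$ by construction, since Lawlor necks are embedded and the two sheets at a centre are transverse. They pass to $L_\tau$ by (\ref{eq-small}) and elliptic regularity. If $\beta$ is balanced and divergence-free, then Lemma \ref{lem-transplant} and (\ref{eq-lip}) give $\|D\cF_{\beta_*}\widehat\beta\|_0\leq C\eta\|\beta\|$. The form $\widehat\beta-\cR_*D\cF_{\beta_*}\widehat\beta$ is harmonic on $L_\tau$, and differs from $\widehat\beta$ by at most $C\eta^{1/2}\|\beta\|$ in norm.
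\end{proof}

\section{Existence of Special Lagrangian Conifolds}\label{sec-5}

We now extend a large dilate of any straight conifold to a network whose constants depend only on the cones. In \S\ref{sec-5.1} we solve the Poisson equation on the conifold, at the cost of introducing charges. In \S\ref{sec-5.2} we carry these charges away through flat tori.

\subsection{The Poisson Equation with Poles}\label{sec-5.1}

On $\lambda L$, let $r$ be the intrinsic distance to the vertices, with $r=\infty$ on closed components. Take $\rho=\min\{1,r\}$, $w_0=\rho^{\mu-2}$ and $w_1=\rho^{\mu-1}$.

\begin{proposition}[Solvability with Poles]\label{prop-poles}
There are $K$ and $d$, depending only on $n$, $\mu$ and the cones, with the following property. If $L$ is a straight conifold and $\lambda$ is sufficiently large, then $\lambda L$ contains disjoint finite sets $Z_+,Z_-$ of marked points. The $d$-balls about them are disjoint and lie in $\{r\geq 1\}$, the set $Z_+$ meets every component, and:
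\begin{itemize}
\item[(a)] For each $f$ with $\|f\|_0<\infty$, there is a form $\beta$ with poles in $Z_+$, linear in $f$, such that $\dv\beta=f$ and $\|\beta\|\leq K\|f\|_0$.
\item[(b)] There is a divergence-free form with poles, of norm at most $K$, whose charges are at least $1$ on $Z_+$ and at most $-1$ on $Z_-$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) We choose large constants $R$, $r_0$, $R_1$, in this order and independently of $L$, and then take $\lambda$ large. Let $Z_1$ be a maximal $1$-separated subset of $\{r\geq r_0\}$. Suppose that $\|f\|_0=1$. Using a partition of unity with bounded derivatives, write
\[f=\sum_{p\in Z_1}f_p+\sum_{j=1}^kf_j,\]
where $f_p$ is supported in $B(p,2)$ and $f_j$ is supported in $\cone_j\cap\{r\leq r_0+2\}$.

\emph{The terms $f_p$.} If $r_0$ and $\lambda$ are large, the metric on $B(p,3R)$ is as close as we like to the Euclidean metric in normal coordinates. In these coordinates, put
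\[v_p:=|S^{n-1}|^{-1}G*f_p,\qquad c_p:=-|S^{n-1}|^{-1}\textstyle\int f_p\,dx.\]
The leading terms of $v_p$ and $c_pG$ cancel at infinity, so
\[|\nabla^j(v_p+c_pG)|\leq C(n,j)\,|x|^{1-n-j}\qquad\text{for }|x|\geq3.\]
Let $G_p$ be the function on $B(p,3R)$ which is harmonic for the true metric, apart from a pole of charge $1$ at $p$, and which equals $G$ on the boundary. Let $u_p$ be $v_p+c_pG_p$, cut off between the radii $R$ and $2R$. Then $\Delta u_p-f_p$ extends across $p$ and is supported in $B(p,2R)$. Its H\"older norm is at most $C(n)R^{-n-1}+o(1)$, where $o(1)\to0$ as $r_0,\lambda\to\infty$ with $R$ fixed.

Each point lies in at most $C(n)R^n$ of the balls $B(p,2R)$. We may therefore choose $R$, and then $r_0$, so that the sum of these errors has norm at most $\frac14$ for all large $\lambda$.

\emph{The terms $f_j$.} Let $\phi_i$ be an orthonormal basis of eigenfunctions on the link of $\cone_j$, and let $\gamma_i\geq0$ be such that $r^{\gamma_i}\phi_i$ is harmonic. We use the standard expansion of solutions on a cone \cite{LM,Marshall}. The Green's potential $v$ of $f_j$ on $\cone_j$ solves $\Delta v=f_j$ and is $O(r^{2-n})$ at infinity. Since no $\gamma_i$ equals $\mu$, it satisfies
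\[v=\sum_{\gamma_i<\mu}b_ir^{\gamma_i}\phi_i+O(r^\mu)\]
at the vertex. The coefficients $b_i$ and the implied constants are bounded in terms of $\cone_j$, $\mu$ and $r_0$.

For the Green's function with pole at a point $q$ of $\{r=2\}$, the coefficient $b_i$ is $\phi_i(q/2)$ times a nonzero constant depending only on $i$. The $\phi_i$ are linearly independent. Hence there is a finite set of such points $q$, depending only on $\cone_j$ and $\mu$, whose coefficient vectors span. Subtracting from $v$ a bounded combination of their Green's functions, chosen linearly in $f_j$, makes it $O(r^\mu)$ at the vertex. Cut the result off between $R_1$ and $2R_1$ to obtain $u_j$. The error is at most $C(r_0)R_1^{-n}$, which is less than $\frac14$ for large $R_1$.

Let $Z_+$ consist of $Z_1$ and the points $q$. The balls of some fixed radius $d_0$ about these points are disjoint. The map $f\mapsto d(\sum u_p+\sum u_j)$ is bounded independently of $L$ and $\lambda$, and is a right inverse of the divergence up to an error of norm $\frac12$. A Neumann series proves (a), with $d_0$ in place of $d$.

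(b) For each $p\in Z_+$, choose a point $p'$ at a small distance $\sigma$ from $p$, and let $Z_-$ be the set of these points. On $B(p,d_0)$, take the difference of the Dirichlet Green's functions with unit charges at $p$ and $p'$, and cut it off between the radii $d_0/2$ and $3d_0/4$. The sum $v$ of these functions satisfies $\|\Delta v\|_0\leq C\sigma$ away from the poles.

Let $\beta$ be the form given by (a) for this error. Then $2(dv-\beta)$ is divergence-free, with charges $2+O(\sigma)$ on $Z_+$ and $-2$ on $Z_-$. Fix $\sigma$ small and take $d=\sigma/3$. Replacing $d_0$ by $d$ changes the bounds only by a fixed factor.
\end{proof}

\subsection{Chains of Tori}\label{sec-5.2}

On a flat torus with marked points $p_1,\dots,p_m$, we take
\[\rho=\max\{1,\dist(\cdot,\{p_i\})\},\qquad w_0=\rho^{-n-1},\qquad w_1=\rho^{2-n}.\]
These satisfy (N1) with a dimensional constant, because $n\geq3$. Moreover $\int w_0\leq C(n)m$.

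\begin{lemma}[Solvability on Large Tori]\label{lem-tori}
Let $T$ be a flat $n$-torus and let $q_1,\dots,q_m\in T$, not necessarily distinct. There are a finite cover of $T$ and lifts $p_i$ of the $q_i$, with disjoint embedded unit balls, such that the following holds. If $\int f+|S^{n-1}|\sum c_i=0$, then the solution of
\[\Delta u=f+|S^{n-1}|\sum c_i\delta_{p_i}\]
satisfies $\|du\|\leq C(\|f\|_0+\max|c_i|)$, where $C$ depends only on $n$ and $d$.
\end{lemma}

\begin{proof}
Write $T=\R^n/\Gamma$ and fix distinct $y_1,\dots,y_m\in T$. For a large integer $M$, use the cover $\R^n/M\Gamma$, and choose $p_i$ within bounded distance of $My_i$. Let $C'$ denote constants which may depend on $T$, $m$ and the $y_i$, but not on $M$. By scaling, the Green's function of the cover has gradient at most $C(n)\dist(x,y)^{1-n}+C'M^{1-n}$.

Assume that $\|f\|_0+\max|c_i|=1$, and split $f$ according to the nearest marked point. Put $D=1+\dist(x,p_i)$. By treating the regions $\dist(x,y)<D/2$ and $\dist(x,y)\geq D/2$ separately, we find
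\[\int\dist(x,y)^{1-n}\big(1+\dist(y,p_i)\big)^{-n-1}dy\leq C(n)D^{1-n}.\]
All marked points other than the nearest one are at distance at least $M/C'$ from $x$. Therefore
\[|du|\leq C\rho^{1-n}+C'M^{1-n}\]
outside the balls $B(p_i,d)$. On the unit ball about $p_i$, the same bound holds after subtracting $c_idG$. Since $\rho\leq C'M$, the last term is at most $\rho^{2-n}$ once $M$ is large. Schauder estimates at scale $\rho$ complete the proof.
\end{proof}

Suppose we are given a conifold with disjoint finite subsets $Z_\pm$. We \emph{attach chains} as follows. Fix a flat torus $T_0$ parallel to $\R^n$. For $p\in Z_+$, apply Lemma \ref{lem-chain}(b) to $P_0=P_p$. Take flat tori parallel to $P_1,\dots,P_{\ell-1}$, the first of them passing through the image of $p$, as new components. Join $p$ to the first torus by an edge. Then join each torus to the next, and the last to $T_0$, at points of intersection. Each edge has its point $e^+$ on the earlier component. For $p\in Z_-$, use the second sequence of planes and reverse all edges. The result is a network in which every torus other than $T_0$ has exactly two marked points, one of each sign.

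\begin{theorem}[Immersed Stabilisation]\label{thm-immersed}
For every straight conifold $L$ in $X$, there is an unobstructed special Lagrangian conifold with the same vertices and cones which is diffeomorphic to a stabilisation of $L$.
\end{theorem}

\begin{proof}
\emph{The network.} Let $L'$ be any straight conifold with the given cones and with $|\theta|\leq\frac1{100}$. For large $\lambda$, attach chains to $\lambda L'$ at the sets $Z_\pm$ of Proposition \ref{prop-poles}. Replace each of the attached tori, including $T_0$, by the cover given by Lemma \ref{lem-tori}. We claim that the resulting network $S$ satisfies (N1)--(N4) with $\mathcal K=\mathcal K_0$, and with $K,d$ depending only on $n$, $\mu$ and the cones. Conditions (N1) and (N2) are immediate, after decreasing $d$ if necessary.

For (N3), let $\int_Sf=0$. First solve the equation on $\lambda L'$ by Proposition \ref{prop-poles}(a). This determines the charge on the first edge of each chain. On each intermediate torus $T$, the condition
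\begin{equation}\label{eq-compat}
\int_Tf+|S^{n-1}|\sum_{p\in T}c_p=0
\end{equation}
determines the charge on the next edge. We have $|\int_Tf|\leq C(n)\|f\|_0$, and every chain has $\ell$ edges, so all charges are bounded by $C\|f\|_0$. By the divergence theorem, (\ref{eq-compat}) holds with $\lambda L'$ in place of $T$. Since $\int_Sf=0$ and the charges are balanced, it then holds on $T_0$ as well. Lemma \ref{lem-tori} now gives the required solution on every torus.

For (N4), start from the form of Proposition \ref{prop-poles}(b) and argue in the same way with $f=0$. The charge $c_e$ is constant along each chain, and is at least $1$ by our choice of directions. This proves the claim.

\emph{The choice of $L'$.} Let $\tau=\tau_0(n,K,d,\mathcal K_0)$, which we may take to be small. It does not depend on $L'$. By Proposition \ref{prop-reduce}, we may replace $L$ by a straight conifold with $|\theta|\leq\tau^{n+1}/4$.

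Write $\mathcal O=\Z+\Z\xi$. The periods of $\Omega$ lie in $\mathcal O$, so this conifold has $\int\im\Omega=j\im\xi$ for some $j\in\Z$. Add, as a further component, the flat Lagrangian torus with lattice basis $(M-j\xi)e_1,e_2,\dots,e_n$. Its period is $M-j\xi$, and its angle tends to zero as the integer $M$ tends to infinity. We obtain a straight conifold $L'$ with $\int_{L'}\im\Omega=0$ and $|\theta|\leq\tau^{n+1}/4$.

On $\lambda L'$, the angle vanishes on $\{r\leq2\}$ for large $\lambda$, and its derivatives tend to zero uniformly as $\lambda\to\infty$. The attached tori are special. Hence $S$ satisfies the hypotheses of Theorem \ref{thm-glue} for large $\lambda$. Rescaling $L_\tau$ by $\lambda^{-1}$ gives the result.
\end{proof}

\section{Self-Intersections}\label{sec-6}

The conifold of Theorem \ref{thm-immersed} may meet itself in a complicated set. In this section we add further necks, in order to create enough deformations for Sard's theorem to apply. We then remove the double points when $n=3$.

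\subsection{Interpolation by Forms with Poles}

The next lemma is a duality argument of the kind used in the Lax-Malgrange approximation theorem.

\begin{lemma}[Interpolation]\label{lem-runge}
Let $L$ be an unobstructed special Lagrangian conifold, let $U\subset L$ be nonempty and open, and let $y_1,\dots,y_m\notin\overline U$ be distinct. Then divergence-free forms with finitely many poles, all in $U$, take arbitrary values at $(y_1,\dots,y_m)$.
\end{lemma}

\begin{proof}
Suppose that a functional $\Lambda(\beta)=\sum\beta(v_i)$, with $v_i\in T_{y_i}L$, vanishes on all such forms, including those with no poles. Let $\cR$ be a right inverse of the divergence, and fix $\phi_0\in C^\infty_c(L)$ with integral $1$. Define a distribution by
\[\Psi(\phi):=\Lambda\Big(\cR\big(\phi-\phi_0\textstyle\int\phi\big)\Big).\]
For $u\in C^\infty_c(L)$, the form $\cR\Delta u-du$ is harmonic, so $\Psi(\Delta u)=\Lambda(du)$. In particular, $\Psi$ is a harmonic function away from the $y_i$.

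Given $p,q\in U$, cut off local Green's functions to obtain $v$, compactly supported in $U$, with $\Delta v=\delta_p-\delta_q+\phi$ and $\phi$ smooth. Since $\Lambda$ vanishes on $dv-\cR\phi$, we have $\Psi(\phi)=0$. Since $\Psi$ is harmonic on $U$, this gives $\Psi(p)=\Psi(q)$. By unique continuation, $\Psi$ is constant on the connected manifold $L\setminus\{y_i\}$.

Thus $\Psi$ differs from a constant by a distribution supported at the $y_i$, and $\Delta\Psi$ either vanishes or has order at least two. But $u\mapsto\Lambda(du)$ has order at most one. Hence all $v_i=0$.
\end{proof}

\subsection{General Position}

\begin{proposition}[General Position]\label{prop-generic}
Let $L$ be an unobstructed special Lagrangian conifold in $X$. Then there is another, with the same vertices and cones and diffeomorphic to a stabilisation of $L$, which omits its vertices and whose only multiple points are finitely many transverse double points.
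\end{proposition}

\begin{proof}
We use the following operation three times. Let $Z\subset L$ be a finite set, divided into nonempty parts $Z_\pm$. Attach chains at $Z_\pm$, using embedded tori. As $p\in Z$ moves in $L$, the first torus of its chain moves through an open set of translates, because it is transverse to $L$ at $p$. So, after moving $Z$ slightly and translating the tori, we may assume that:
\begin{itemize}
\item the tori miss the vertices, and the centres are distinct;
\item no third sheet passes through a centre, except possibly a further sheet of $L$ through the image of a point of $Z$.
\end{itemize}
Since $L$ is unobstructed, the equation $\dv\beta=f$ can be solved on each component with any prescribed charges satisfying (\ref{eq-compat}). Hence any charges on $Z$ with sum zero extend to a divergence-free balanced form, and (N1)--(N4) hold for some constants. We apply Theorem \ref{thm-glue} with $\tau$ small.

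\emph{Step 1: injective points.} Perform the operation with any $Z$. At a suitable point $y$ of a new neck, $|A|$ is comparable to $\tau^{-1}$. The finitely many other sheets through $F(y)$ have bounded curvature. Special Lagrangians are real analytic, so each of these sheets meets the neck, near $y$, in a proper analytic subset. The new conifold, which we again call $L$, therefore has a nonempty open subset $U$ such that each point of $\overline U$ is the only preimage of its image, and this image is not a vertex.

\emph{Step 2: the vertices.} The set $B$ of points of $L$ which map to vertices is finite. By Lemma \ref{lem-runge}, we may choose $Z\subset U$ so that divergence-free forms with poles in $Z$ take arbitrary values at each point of $B$. This property survives a small displacement of $Z$. Perform the operation.

By Theorem \ref{thm-glue}(b), all points of $L_\tau$ which map to vertices are close to $B$, and a finite-dimensional space of harmonic forms spans the cotangent space at each of them. Let $F_a$ be the corresponding family of special Lagrangians. Then $(a,y)\mapsto F_a(y)$ is transverse to the vertices for small $a$. Since $n<2n$, Sard's theorem gives a small $a$ for which $F_a$ omits the vertices. Rename this conifold $L$. Its new necks again provide a set $U$ as in Step 1.

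\emph{Step 3: multiple points.} The ends of $L$ are embedded, and no other sheet approaches a vertex. So the pairs and triples of distinct points with a common image form compact sets. By Lemma \ref{lem-runge} and compactness, we may choose $Z\subset U$ so that divergence-free forms with poles in $Z$ take arbitrary values at each of these pairs and triples. Attach chains to obtain a network $S$. No third sheet now passes through any centre.

A constant form on one of the tori, extended by zero, is also balanced and divergence-free. Consider distinct points $y_1,\dots,y_m\in S$, with $m\in\{2,3\}$, whose common image is not a centre. At most one of them lies on any given torus. If any of them lies on $L$, number them so that $y_1$ does. Then there are divergence-free balanced forms which vanish at $y_1$ and take arbitrary values at the other points. Indeed, if at least two of the points lie on $L$, we first prescribe the values on $L$. In every case we then adjust the values on the tori by constant forms. By compactness, a finite-dimensional space of forms suffices.

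By Theorem \ref{thm-glue}(b), the multiple points of $L_\tau$ stay away from the centres and converge to multiple points of $S$. For small $\tau$ we therefore obtain a family $F_a$ through $L_\tau$ such that the maps
\[(a,y_1,\dots,y_m)\longmapsto\big(F_a(y_i)-F_a(y_1)\big)_{2\leq i\leq m}\in X^{m-1},\]
defined for small $a$ and distinct $y_i$, are transverse to zero. By Sard's theorem, for almost every small $a$ the double points of $F_a$ are transverse, and hence finite in number. There are no triple points, because $3n<4n$.
\end{proof}

\begin{lemma}[Removing Double Points]\label{lem-double}
Let $L$ be an unobstructed special Lagrangian conifold in a flat Calabi-Yau threefold. Suppose that it omits its vertices, and that its only multiple points are finitely many transverse double points. Then some stabilisation of $L$ is an embedded unobstructed special Lagrangian conifold with the same vertices and cones.
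\end{lemma}

\begin{proof}
As $n=3$, the tangent planes at each double point form a Lawlor pair in one of the two orders. Make every double point an edge. Since $L$ is unobstructed, (N3) holds with all charges zero, and (N4) holds with all $c_e=1$. Now apply Theorem \ref{thm-glue} and Remark \ref{rem-local}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-C}]
Combine Theorem \ref{thm-immersed}, Proposition \ref{prop-generic} and, if $n=3$, Lemma \ref{lem-double}. We note that the resulting conifold is unobstructed, and that it is not flat, since it contains necks.
\end{proof}

\section{Prescribed Singularities and Examples}\label{sec-7}

It remains to supply straight conifolds to which Theorem \ref{thm-C} can be applied, and to transfer the result to $\widehat X$. We close with some examples.

\subsection{Singularities in Flat Tori}

\begin{proof}[Proof of Theorem \ref{thm-A}]
Apply Theorem \ref{thm-C} to the conifold of Proposition \ref{prop-close}.
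\end{proof}

Let $L$ be an oriented Riemannian $n$-manifold which is compact apart from ends isometric to punctured neighbourhoods of $0$ in $\cone_1,\dots,\cone_k$. A \emph{formal special Lagrangian structure} on $L$ is a bundle map $\Phi\colon TL\to\C^n$ which sends oriented orthonormal frames to special unitary bases, and which is the inclusion of $T\cone_j$ near each vertex. Haskins and Pacini \cite{HP} used formal structures of this type, together with the $h$-principle, to study Lagrangian fillings of links.

\begin{theorem}[Topological Criterion]\label{thm-formal}
Let $x_1,\dots,x_k\in X$ be distinct. There is a special Lagrangian conifold in $X$ with vertices $x_j$ and cones $\cone_j$ if and only if some $L$ as above has a formal special Lagrangian structure. In that case the conclusion of Theorem \ref{thm-C} holds for $L$.
\end{theorem}

\begin{proof}
The differential of a special Lagrangian conifold converges to the inclusion of $T\cone_j$ at each vertex. After a small change on the ends, it is a formal structure.

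For the converse we use the relative Gromov-Lees theorem \cite[Ch.~16]{EM}. It states that if an exact Lagrangian immersion into $\C^n$ is given near a closed subset of $L$, and its differential extends to a fibrewise injective map $\Phi\colon TL\to\C^n$ with Lagrangian image, then it extends to a Lagrangian immersion $F$ of $L$. Moreover, $dF$ is homotopic to $\Phi$ through such maps, relative to the closed subset.

Apply this to the exact Lagrangians $\tilde x_j+\cone_j$, where $\tilde x_j\in\C^n$ lifts $x_j$. The phase of $F$ is then homotopic to the constant $1$ relative to the ends. So $F$ has a grading which vanishes on all ends, and it projects to a straight conifold in $X$. Now apply Theorem \ref{thm-C}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-B}(a)]
Identify the ends of the interior of $W$ with those of the cones, compatibly with orientations, and extend the cone metrics. Since $W$ is parallelisable, a formal structure amounts to a map to $\SU(3)$ which is prescribed near the vertices. The ends have the homotopy type of surfaces and $\SU(3)$ is $2$-connected, so such a map exists. Apply Theorem \ref{thm-formal}.
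\end{proof}

\subsection{A Simply Connected Threefold}

\begin{proof}[Proof of Theorem \ref{thm-B}(b)]
Take $\mathcal O=\Z[\varsigma]$, and let $L\subset X$ be the embedded unobstructed conifold of part (a). Let $Y=\widehat X\setminus E$, with its flat structure.

\emph{Passing to the quotient.} For almost every $v\in X$, the set $\overline L+v$ misses the $27$ fixed points. By Sard's theorem, it also meets $\varsigma(\overline L+v)$ transversally and away from the vertices, since multiplication by $1-\varsigma$ is a covering of $X$.

Suppose that $x,\varsigma x,\varsigma^2x$ all lie in $L+v$. Then the points $a_j=\varsigma^jx-v$ of $L$ satisfy
\[a_0+\varsigma a_1+\varsigma^2a_2=0,\qquad a_0+a_1+a_2=-3v.\]
The first equation defines an analytic subset of $L^3$, which projects injectively to the first two factors. If it had dimension $6$, there would be nonempty open sets $U_0,U_1\subset L$ with $U_0+\varsigma U_1\subset-\varsigma^2L$. Differentiating would give $T_{a_0}L=\varsigma T_{a_1}L$ on $U_0\times U_1$, and $L$ would be flat by analyticity. So the subset has dimension at most $5$, and the second equation fails on it for almost every $v$.

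A generic translate of $L$ therefore projects to a conifold in $Y$ satisfying the hypotheses of Lemma \ref{lem-double}. We obtain an embedded unobstructed special Lagrangian conifold $L'\subset Y$.

\emph{Perturbing the metric.} As $t\to0$, the metrics $\omega_t$ converge to the flat metric $\omega$, smoothly on compact subsets of $Y$ \cite{Tosatti}. Their normalised holomorphic volume forms $\Omega_t$ may be taken to be positive multiples of $\Omega$, and they converge to $\Omega$. The form $\omega_t-\omega$ is exact on $Y$. Moser's argument gives embeddings $\Psi_t\to\mathrm{id}$ of a neighbourhood of $\overline{L'}$, with $\Psi_t^*\omega_t=\omega$.

At each vertex, $\Psi_t^*\Omega_t$ differs from $\Omega$ by a linear symplectic map close to the identity. After composing $\Psi_t$ with small Hamiltonian diffeomorphisms which fix the vertices, we may assume that $\Psi_t^*\Omega_t=\Omega$ at the vertices. On $L'$, define
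\[\cF_t(\beta)\,\vol:=F_\beta^*\Psi_t^*\im\Omega_t.\]
Since $\Psi_t^*\Omega_t-\Omega=O(r)$ and $\mu<3$, the map $\cF_t$ acts between the weighted spaces given by (\ref{eq-endweights}), and converges to $\cF$ in $C^1$ near $\beta=0$. Its values have integral zero, as $[\im\Omega_t]$ is a multiple of $[\im\Omega]$. Because $L'$ is unobstructed, the implicit function theorem gives solutions $\beta_t\to0$ of $\cF_t(\beta_t)=0$. For small $t$, the map $\Psi_t\circ F_{\beta_t}$ is the required embedding.
\end{proof}

\subsection{Examples}

\begin{example}
Theorem \ref{thm-A} applies to the Harvey-Lawson cone over $T^{n-1}$ for every $n\geq3$, and to all of the homogeneous cones considered in \cite[\S7]{MW}. By Theorem \ref{thm-B} with $k=1$, each regular cone in $\C^3$, whatever its genus or stability index, is the only singularity of some compact embedded special Lagrangian.
\end{example}

\begin{example}\label{ex-wu}
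Let $\SU(3)$ act on $\C^6=\mathrm{Sym}^2\C^3$. The orbit of a suitable multiple of the identity matrix is the link of a special Lagrangian cone. This link is the Wu manifold $\SU(3)/\SO(3)$, which bounds no compact manifold; compare \cite{HP}. The links of double points are pairs of spheres. So this cone cannot be the only singularity of a compact special Lagrangian, even if double points are allowed. The two vertices in Theorem \ref{thm-A} are therefore the fewest possible for this cone.
\end{example}

\begin{example}
Take $k=0$ in Theorem \ref{thm-formal}. If a closed connected oriented $n$-manifold has trivial complexified tangent bundle, then it has a formal structure, obtained from a unitary trivialisation by dividing one vector by the determinant. It is therefore a connected summand of a closed immersed special Lagrangian in $X$. By Theorem \ref{thm-B}, every closed connected orientable $3$-manifold is a connected summand of a smooth embedded special Lagrangian in the flat torus $\C^3/\Z[i]^3$, and of one in $\widehat X$.
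\end{example}

\end{document}
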